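# Almost all finite simple groups of Lie type over a given finite field are Galois groups over ℚ

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite field 𝔽_q, all but finitely many finite simple groups of Lie type over 𝔽_q occur regularly as Galois groups over ℚ(t), and so do their simply connected covers. This answers a question of Thompson for these groups. We also realize Sp_{2n}(p) for all primes p once n exceeds an absolute constant. The proofs use middle convolution.

## 1. Introduction

Call a finite group *regular* if it is the Galois group of an extension of ℚ(t) in which ℚ is algebraically closed. Quotients of regular groups are regular. By Hilbert's irreducibility theorem, a regular group is a Galois group over every number field.

Thompson asked whether, for a given finite field 𝔽_q, almost all finite groups of Lie type G(𝔽_q) are regular (see the introduction of [DR3]).

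**Theorem A.** *For every prime power q there is an n₀(q) such that, for all n ≥ n₀(q), the groups*

SL_n(q), SU_n(q), Sp_{2n}(q), Spin_{2n+1}(q), Spin⁺_{2n}(q), Spin⁻_{2n}(q)

*are regular. Hence all but finitely many finite simple groups of Lie type over 𝔽_q are regular.*

**Theorem B.** *There is an absolute constant n₀ such that Sp_{2n}(p) and PSp_{2n}(p) are regular for all n ≥ n₀ and all primes p.*

Section 6.6 extends Theorem A to every isogeny type in type A. For even q, this covers every absolutely almost simple G of large rank. For odd q, we do not treat the non-simply-connected algebraic groups of types B, C, D, such as PGSp_{2n}. We do not optimize n₀(q). The classification of finite simple groups is used through [GS].

### Previous results

- Belyi [Be] realized the classical groups over ℚ^ab.
- Over ℚ, Völklein [V], Thompson–Völklein [TV] and Dettweiler–Reiter [DR1] treated particular families of large rank. These include GL_n(q) for odd q, and Sp_{2n}(q) for odd q < n.
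- Dettweiler and Reiter [DR3], using [D], realized SL_n(q) for odd q > 3 and n > 8φ(q−1)+11.
- Nesterov [N] realized series of groups PSL_n(q) and PSU_n(q) over ℚ, under congruence conditions linking n and q.
- Over prime fields, Zywina [Z] proved that Ω_{2n+1}(p) and PΩ⁺_{4n}(p) are regular for n ≥ 2 and p ≥ 5. Further cases, mostly under congruence conditions, are in [Z] and [MM].

To my knowledge, Theorem A was open for general q for the unitary groups, the simple orthogonal groups of even dimension and the spin groups. It was also open for the linear and symplectic groups over a general field of characteristic 2. For n ≥ 3, the earlier realizations of PSp_{2n}(p) known to me all restrict p.

### Method

We use the idea by which Dettweiler and Reiter constructed motives of type G₂ [DR2]. One applies Katz's middle convolution [K2] to elementary local systems over ℚ, follows the local monodromy, and identifies the resulting group from it. Our operation is multiplicative middle convolution with a hypergeometric local system, which packages a chain of Katz's convolutions and twists.

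The main difficulty is arithmetic. Determinants, spinor norms and the obstruction to lifting to Spin must vanish over ℚ, and not only over ℚ̄. We give the hypergeometric kernel long Jordan blocks at 0. The unknown Galois representation in the degenerate fibre then occurs with a multiplicity that we control, and its invariants cancel (Lemma 4). Enough freedom remains to reach every large dimension and both orthogonal types.

## 2. Convolution

Let q = p^f. The coefficient field 𝔽 is 𝔽_q, or 𝔽_{q²} in the unitary case.

A *local system* F is a continuous finite-dimensional 𝔽-representation of the absolute Galois group of ℚ(x). We view it as a lisse sheaf on an open subset of 𝔾_m, extended to 𝔾_m by j_*. Geometric statements concern the associated sheaf on ℂ^×. *Irreducible* means geometrically absolutely irreducible.

For s ∈ ℂ^×, let T_s be the local monodromy. The *drop* of a linear map T is rank(T−1). Put

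d(F) = Σ_{s∈ℂ^×} drop(T_s) = −χ(ℂ^×, F).

Let T₀ and T_∞ be the monodromies along a small and a large counterclockwise circle. They define modules F(0) and F(∞) over Λ = 𝔽[X, X⁻¹]. We identify finite-dimensional Λ-modules with locally constant sheaves on ℂ^×. We write I₀ ⊂ D₀ for the inertia and decomposition groups at 0, and Φ_i for the cyclotomic polynomials.

Call (A,B) *admissible* if A and B are products of cyclotomic polynomials, have the same even degree k and constant term 1, and are coprime mod p. Both are then palindromic.

**Lemma 1.** *For admissible (A,B) there is an irreducible 𝔽_p-local system K of rank k, ramified only at 0, 1, ∞, such that:*

- *K(0) ≅ Λ/A, K(∞) ≅ Λ/B, and T₁ is a transvection;*
- *H¹_c(𝔾_{m,ℚ̄}, K) is the trivial Galois module of dimension one.*

*If p = 2 or p ∤ A(1)B(1), then K has a perfect alternating pairing with values in 𝔽_p(1).*

*Proof.* We use Levelt's theorem [BH, §3], whose proof works over any field. Up to conjugacy there is exactly one pair T₀, T_∞ with characteristic polynomials A, B and with rank(T₀−T_∞) = 1. It consists of the companion matrices and is absolutely irreducible.

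Galois conjugation raises local monodromies to powers in Ẑ^×, up to conjugacy, so it preserves these conditions. Hence the representation extends projectively to the arithmetic fundamental group. Split that group by a rational tangential base point at 1. Then Gal(ℚ̄/ℚ) preserves the line im(T₁−1). Normalizing it to act trivially on this line gives a linear extension, as in [Be]. The space H¹_c has dimension d(K) = 1, and a constant twist makes it trivial.

By uniqueness K is geometrically self-dual, so it has a pairing into a constant character ν. For odd p the pairing is alternating, since a transvection preserves it. In characteristic 2, an invariant symmetric form on an irreducible module of dimension greater than 1 is alternating, because v ↦ ⟨v,v⟩ is semilinear and invariant.

If p ∤ A(1)B(1), then H¹_c = H¹, and Poincaré duality gives ν = 𝔽_p(1). If p = 2, both characters are trivial. ∎

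The *middle convolution* F⋆K is the local system whose stalk at a general t is

im( H¹_c(𝔾_{m,ℚ̄}, F_x ⊗ K_{t/x}) → H¹(𝔾_{m,ℚ̄}, F_x ⊗ K_{t/x}) ).

We use the same notation for sheaves on ℂ^×. Until the end of Section 4, F is irreducible of rank r with d = d(F) > 1, and V = F⋆K has rank n. Let K′ be the kernel attached to (B,A).

The next two propositions adapt ideas of Katz [K1, K2] and Gabber–Loeser [GL]. We give proofs because our coefficients are finite.

**Proposition 2.**

(a) *V is irreducible, and V⋆K′ ≅ F geometrically.*

(b) *For s ∈ ℂ^× there is a T_s-equivariant isomorphism (T_s−1)V ≅ (T_s−1)F. In particular d(V) = d.*

(c) *If K has the pairing of Lemma 1, then a nondegenerate Galois-invariant symmetric, alternating or hermitian form on F induces one of the same kind on V.*

*Proof.* (a) Extend coefficients to 𝔽̄ and shift sheaves to make them perverse. Call a perverse sheaf *negligible* if it is lisse on all of ℂ^×. All other irreducible perverse sheaves have positive Euler characteristic.

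The !-convolution of two non-negligible irreducibles is perverse. One inequality is Artin's vanishing theorem. The other holds because H²_c(P_x ⊗ P′_{t/x}) is nonzero for only finitely many t. Convolution with a lisse sheaf is lisse. So, modulo negligible constituents, convolution makes the free abelian monoid on the non-negligible irreducibles into a semiring. Its unit is the skyscraper δ₁, and the Euler characteristic is multiplicative.

Geometrically, K′ is the pullback of K^∨ by x ↦ 1/x. Thus K ∗_! K′ has δ₁ as a quotient. It has Euler characteristic 1, so [K][K′] = 1. Multiplication by [K] is therefore an automorphism of the monoid, and F ∗_! K has exactly one non-negligible constituent. This constituent is not a skyscraper, since d > 1.

Let L be lisse of rank one on ℂ^×. By the Künneth formula, the compactly supported cohomology of (F ∗_! K) ⊗ L lies in perverse degree 0. A negligible quotient would contribute in degree 1 for some L, so there is none. Dually, F ∗_* K has no negligible subobject. The map F ∗_! K → F ∗_* K has lisse cone. Its image, which is V, is therefore the non-negligible constituent. This proves (a).

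(b) The space (T_s−1)V is the space of vanishing cycles of V at s, and negligible constituents do not affect it. The family xy = t is locally trivial near its ends. On the fibre xy = s, the sheaf F ⊠ K has vanishing cycles only at (s,1). By the Thom–Sebastiani theorem [Ma], they form the tensor product of the vanishing cycles of F at s and of K at 1, compatibly with monodromy. The second factor is a line with trivial monodromy.

(c) Apply Poincaré duality. The sign of the pairing on K cancels the sign of the cup product, and the Tate twists cancel. For alternating forms in characteristic 2, use the remark in the proof of Lemma 1. ∎

## 3. The degenerate fibres

Let P be irreducible with d(P) > 0. Let M_!(P) and M_*(P) be H¹_c and H¹ of P ⊗ Λ on ℂ^×, where Λ has monodromy X⁻¹. Every twist of P by a lisse rank one sheaf has cohomology only in degree 1, with or without supports. So both modules are free of rank d(P), and their formation commutes with tensoring by Λ-modules. The two boundary circles give an exact sequence

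0 → M_!(P) → M_*(P) → P(0) ⊕ P(∞) → 0.  (1)

For a finite-dimensional Λ-module J we obtain

P⋆J = im( M_!(P) ⊗_Λ J → M_*(P) ⊗_Λ J ).  (2)

In particular K⋆J ≅ AB·J. Also P⋆J ≅ J^{d(P)} if J shares no eigenvalue with P(0) ⊕ P(∞).

**Proposition 3.**

(a) *There is a constant c₀, depending only on r and k, such that at least d − c₀ invariant factors of V(0) equal A, and at least d − c₀ invariant factors of V(∞) equal B.*

(b) *If no eigenvalue of F(0) is a root of A, then V(0) ≅ (F⋆(Λ/A)) ⊕ AB·F(0).*

(c) *Suppose that p ∤ A(1)B(1), and that no eigenvalue of F(0) ⊕ F(∞) is a root of A. Suppose also that either T₀ = 1 on F, or p is odd, T₀² = 1 on F and B(−1) = 0. Then there is a D₀-stable decomposition*

V(0) = W ⊕ Y, *with* Y ≅ (Λ/A)^d *and* W = V^{I₀} ≅ F^{I₀}.

*The last isomorphism is D₀-equivariant. If F has a form, the sum is orthogonal and W is similar to F^{I₀}. In particular n = dim F^{I₀} + kd.*

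*Proof.* For small t, cut ℂ^× along the circle S given by |x| = |t|^{1/2}. Outside S we may replace K by K(0). Inside S we may replace F by F(0). This gives a T₀-equivariant exact sequence

H⁰(S) → (M_!(F) ⊗ K(0)) ⊕ (M_!(K) ⊗ F(0)) → H¹_c(ℂ^×) → H¹(S),

with coefficients in F_x ⊗ K_{t/x}.

The first summand is (Λ/A)^d. The second summand, the spaces H^i(S) and the kernel of H¹_c(ℂ^×) → V all have dimension at most 2rk. Invariant factors interlace under passage to submodules and quotients, so (a) follows at 0. The argument at ∞ is the same.

In case (b), S has no cohomology. Both H¹_c and H¹ then split into an outer and an inner part, and so does V(0). Now apply (2). The two parts are orthogonal, since their classes have disjoint supports.

In case (c), the outer part is Y = (T₀−1)V. The inner part is F^{I₀} ⊗ H¹_c(K), with the product form. Both are D₀-stable because I₀ is normal in D₀.

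It remains to identify the Galois action on the inner part. Extend F over 0 by j_*, and consider F_{t/y} ⊗ K_y on 𝔸¹_t × 𝔾_{m,y}. Its first direct image with compact supports on 𝔸¹_t has stalk F^{I₀} ⊗ H¹_c(K) at 0. The specialization map from this stalk to V(0) is D₀-equivariant. Analytically it is the inclusion of the inner part. Finally, H¹_c(K) is trivial by Lemma 1. ∎

**Lemma 4.** *In the situation of Proposition 3(c), let A = Φ^{k/2}, where Φ = Φ₄ for odd p and Φ = Φ₃ for p = 2.*

(a) *If F is unramified at 0 and |𝔽^×| divides k/2, then det V = det F as Galois characters.*

(b) *Let p be odd, let F be orthogonal, and let 8 divide k. Suppose that T_s has odd order on F for all s ∈ ℂ^×, and that D₀ acts on F^{I₀} through a group of odd order. Then the Galois representation V takes values in Ω(V) and lifts to Spin(V).*

*Proof.* Let u be the unipotent part of T₀ on Y. Put Y_i = (u−1)^i Y = Φ(T₀)^i Y. These subspaces are D₀-stable, and Y_i/Y_{i+1} has dimension 2d for 0 ≤ i < k/2.

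An element of D₀ conjugates u to its power by the cyclotomic character. Hence u−1 identifies each graded piece with the next, up to a twist by the mod p cyclotomic character ω. Writing γ = det(Y₀/Y₁), we get

det(Y_i/Y_{i+1}) = γ ω^{2di}.  (3)

(a) By (3), det Y = (γ ω^{d(k/2−1)})^{k/2} = 1. So det V / det F is trivial on D₀. By Proposition 2(b) it is also unramified on 𝔾_m. It is therefore constant, and so trivial.

(b) The subspace Y_{k/4} is Lagrangian in Y, because Φ is palindromic. The preimage in Spin(Y) of its stabilizer is the group of pairs (g,z) with z² = det(g | Y_{k/4}). By (3), this determinant is γ^{k/4} times an even power of ω. It is thus the square of an 𝔽^×-valued character. So the action of D₀ on Y lifts to Spin(Y). The action on W lifts to Spin(W), since its image has odd order. Hence the action of D₀ on V lifts to Spin(V).

By Proposition 2(b), and since p is odd, each T_s with s ∈ ℂ^× has odd order on V. The determinant and the spinor norm are thus unramified on 𝔸¹ and trivial on D₀. So they are trivial.

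We finish with Mestre's argument [Me]. The obstruction to lifting is a class in Br(ℚ(t))[2]. At a closed point of 𝔾_m the inertia has odd order, so the class is inflated from the residue field and is unramified. Over ℚ((t)) the class vanishes. It therefore lies in Br(𝔸¹_ℚ) = Br(ℚ), and it is zero. ∎

## 4. The geometric monodromy group

Let I(V) be GL(V) in the linear case. Otherwise let it be the isometry group of a given invariant hermitian, alternating or quadratic form. Write I(V)′ for its derived group, which is perfect for large n.

We use Aschbacher's theorem ([A]; [KL, Theorem 1.2.1]) together with the theorem of Guralnick and Saxl [GS, Theorem 7.1], in the following form.

**Fact.** *Let n > 10. Let Γ ≤ I(V) be absolutely irreducible and contain a nontrivial element of drop less than √n/2. If Γ does not contain I(V)′, then one of the following holds, where V̄ = V ⊗ 𝔽̄.*

1. *Γ is imprimitive on V̄.*
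2. *Modulo scalars, Γ is A_c or S_c acting on the fully deleted permutation module.*
3. *Γ preserves both factors of a nontrivial tensor decomposition of V̄.*
4. *Γ normalizes an irreducible group R which is of symplectic (extraspecial) type, or is the base group of a tensor-induced decomposition of V̄.*
5. *Modulo scalars, Γ is defined over a proper subfield of 𝔽.*
6. *I(V) = GL(V), and Γ preserves a nondegenerate bilinear or hermitian form up to scalars.*
7. *p = 2, I(V) = Sp(V), and Γ preserves a nondegenerate quadratic form.*

Call a linear map *full* if every automorphism of 𝔽̄ that permutes its eigenvalues is trivial on 𝔽. In the linear case, require also that no automorphism of 𝔽̄ carries its set of eigenvalues to the set of their inverses.

**Proposition 5.** *Suppose that the coefficient of X in A or in B is nonzero mod p, and that some T_s with s ∈ ℂ^× is full on F. If d exceeds a bound depending only on r and k, then the geometric monodromy group Γ of V contains I(V)′, or case 7 holds.*

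*Proof.* Each T_s with s ∈ ℂ^× has drop at most r on V, and n ≥ d − c₀. So the Fact applies. Let Γ₁ be the normal subgroup generated by these T_s. The quotient Γ/Γ₁ is generated by T₀, and also by T_∞.

*Case 1.* Suppose Γ permutes c ≥ 2 blocks of dimension b transitively. If Γ₁ fixes every block, then V̄(0) and V̄(∞) are induced from 𝔽̄[X^{±c}]. All their invariant factors are then polynomials in X^c. This contradicts Proposition 3(a) and the hypothesis on A and B.

So some T_s moves a block, which forces b ≤ r. Let z(g) be the number of cycles of g on the blocks. Then drop(T_s) ≥ b(c − z(T_s)), and the Riemann–Hurwitz formula gives

z(T₀) + z(T_∞) ≤ d/b + 2.

The module V̄(0) is generated by b·z(T₀) elements, so b·z(T₀) ≥ d − c₀. The same holds at ∞. Hence 2(d − c₀) ≤ d + 2r, which fails for large d.

*Case 2.* Write T_s = λg with g ∈ S_c. If λ ≠ 1, or if g has no fixed point, then drop(T_s) ≥ c/2 − 2 > r. So λ = 1 and g has a fixed point. It follows that drop(T_s) = c − z(g). The modules V(0) and V(∞) are subquotients of modules generated by z(T₀) and z(T_∞) elements. The count in Case 1 now applies with b = 1.

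*Case 3.* Let V̄ = V₁ ⊗ V₂ with dim V₂ ≥ √n. If g₁ is not scalar, then g₁ ⊗ g₂ − 1 is injective on v ⊗ V₂ for any non-eigenvector v of g₁. So Γ₁ acts trivially on ℙ(V₁). The cyclic group Γ/Γ₁ fixes a point of ℙ(V₁), contradicting irreducibility.

*Case 4.* Nontrivial elements of R have drop at least √n. For a base group this follows as in Case 3, and for symplectic type the drop is at least n/2. For g ∈ R, the commutator [T_s, g] lies in R and has drop at most 2r, so it is trivial. Thus every T_s is scalar, and hence trivial. This contradicts d > 0.

*Cases 5 and 6.* Take T_s full. On V it has the same eigenvalues other than 1 as on F, and the eigenvalue 1 has multiplicity greater than n/2. In Case 5, this forces the characteristic polynomial of T_s itself to be defined over the subfield. In Case 6, it forces the multiplier of T_s to be 1. Both conclusions contradict fullness. ∎

## 5. The input local systems

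**Lemma 6.** *Let a finite cyclic group Δ act on a cyclic group Θ of order m. Let E/ℚ(x) be a regular Δ-extension. Then E embeds in a regular (Θ⋊Δ)-extension E′ such that Θ is an inertia group at some point, and E′/E is unramified above 0, ∞ and the branch points of E.*

*Proof.* Write E(ζ_m) = ℚ(x,y) with y nonconstant. For almost all c ∈ ℚ, a place v with y(v) = c has residue field ℚ(x(v)). So infinitely many places of ℚ(x) split completely in E(ζ_m). Choose a place v above one of them, away from the excluded points.

Choose g ∈ E(ζ_m) with valuation 1 at v, and with valuation 0 at the other conjugates of v and above the excluded points. Corestrict the Kummer class of g from H¹(E(ζ_m), Θ) to H¹(ℚ(x), Θ). The resulting class defines a homomorphism to Θ⋊Δ. Its restriction to E(ζ_m) is the sum of the conjugates of the Kummer character. So it has the required ramification, and its geometric image is all of Θ⋊Δ. ∎

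### Seeds

Fix a prime ℓ ≥ 5 not dividing q²−1. Let E_ℓ/ℚ(x) be a regular ℤ/ℓ-extension branched exactly at the primitive ℓ-th roots of unity [MM, I.5]. For ε = ±1, let Θ ⊂ 𝔽̄^× be the subgroup of odd order

m = (q^ℓ − ε)/(q − ε).

We apply Lemma 6 to the following representations, and call the resulting local systems *seeds*.

**Linear and unitary seeds 𝓛^ε.** Take 𝔽 = 𝔽_q for ε = 1, and 𝔽 = 𝔽_{q²} for ε = −1. The space is the degree ℓ extension of 𝔽. The group Θ acts by multiplication, and Δ = ℤ/ℓ acts as the Galois group. The image lies in SL_ℓ(q) for ε = 1. For ε = −1 it lies in SU_ℓ(q), with the form Tr(x y^{q^ℓ}). We use E = E_ℓ.

**Orthogonal seeds 𝓞^ε.** Take 𝔽 = 𝔽_q, Δ = ℤ/ℓ × ⟨σ⟩ with σ² = 1, and E = E_ℓ(√x).

- For ε = 1, the space is 𝔽_{q^ℓ} ⊕ 𝔽_{q^ℓ} with quadratic form Tr(xy). An element θ ∈ Θ acts by (θ, θ⁻¹), the group ℤ/ℓ acts by Frobenius, and σ swaps the summands.
- For ε = −1, the space is 𝔽_{q^{2ℓ}} with quadratic form Tr_{𝔽_{q^ℓ}/𝔽_q}(x^{1+q^ℓ}). The group Θ acts by multiplication, and Δ acts as the Galois group.

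The space has dimension 2ℓ and type ε. It is the regular representation of Δ. The involution σ inverts Θ, so its centralizer is Δ. The local monodromies at 0 and ∞ are conjugate to σ. All others have odd order and even drop.

**Symplectic seed 𝓢, for odd q.** Here Δ = ℤ/4, and E is unramified at 0 and ∞. If q is not prime, take Θ ≤ SL₂(q) cyclic of order q+1, and map a generator of Δ to an element inverting Θ. If q is prime, use instead Θ = ℤ/4 inside the quaternion group Q₈ ≤ SL₂(q), with one cover for all q.

In each seed, Θ acts by distinct nontrivial characters, which Δ permutes transitively.

*A generator of Θ is full.* For 𝓢 this is vacuous if f = 1, and otherwise holds because p^i ≢ ±1 mod q+1 for 0 < i < f. For the other seeds, m > q^{ℓ/2} + 1 and q^ℓ ≡ ε mod m. So p has order exactly ℓf in (ℤ/m)^×/{±1}. If ε = 1, it follows that −1 is not a power of p mod m. If ε = −1, it follows that p has order 2ℓf mod m. These facts give fullness in every case, and also the distinctness of the characters.

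Write δ = d(P) for a seed P. For 𝓛^ε and 𝓞^ε, nontrivial elements of Θ have no fixed vector, and each of the ℓ−1 branch points of E_ℓ has drop ℓ−1 or 2(ℓ−1) respectively. Hence **ℓ does not divide δ**. For 𝓞^ε, δ is even.

### Enlarging a seed

**Lemma 7.** *Fix the following data over ℚ:*

- *a seed P of rank ρ;*
- *a map π: ℙ¹ → ℙ¹ of degree N, étale over 0 and ∞, with π(∞) = ∞;*
- *a squarefree polynomial h, nonconstant if P = 𝓞^ε;*
- *a rank one local system χ, preserving the form on P if there is one.*

*For each j ≥ 1 there is a polynomial u ∈ ℚ[x] of degree j, prime to h, with the following properties. Put*

ψ = hu², F₀ = ψ*P ⊗ χ, F = π_*F₀.

*The preimage Σ under ψ of the singular points of P in ℂ^× avoids π⁻¹{0,∞} and the ramification of χ. The local system F is irreducible, some T_s with s ∈ ℂ^× is full, and*

d(F) = δ(deg h + 2j) + 2ρ(N−1) + b.  (4)

*Here b is the total drop of F₀ at those zeros of h and ramification points of χ that lie in π⁻¹(ℂ^×).*

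*Proof.* Choose u₀ of degree j, prime to h, with a simple rational root β in general position. Thus π(β) ∈ ℂ^× is not a branch point of π, and its fibre contains no other zero of hu₀ and no ramification point of χ. Put u = cu₀, where c is a large integer.

As c grows, the points of Σ approach the zeros of hu₀ without meeting them. So Σ eventually avoids any given finite set, including the critical points of ψ. Each point of Σ near β is the only singular point of F₀ in its π-fibre.

The geometric monodromy of ψ*P contains Θ. It also surjects onto Δ, by the inertia at Σ and at the zeros of h. One local monodromy of F is a generator of Θ acting on a single sheet, and this element is full. Its conjugates generate Θ^N. This group acts by ρN distinct characters, which the monodromy permutes transitively. Hence F is irreducible.

Finally, ψ*P is unramified at the zeros of u, because T₀² = 1 on P. A point x ∈ π⁻¹(ℂ^×) with ramification index e_x contributes drop_x(F₀) + ρ(e_x−1) to d(F). Summing gives (4). ∎

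## 6. Proofs of the theorems

Let χ be trivial unless another choice is stated. Our standard kernels are as follows.

- For odd p and 4 | k: A = (X²+1)^{k/2} and B = (X+1)⁴(X⁴+1)^{k/4−1}.
- For p = 2 and even k ≥ 20: A = Φ₃^{k/2} if 4 | k, and A = Φ₇Φ₃^{k/2−3} otherwise. Take B = Φ₅^aΦ₉^{a′}, with a ∈ {1,3,5} and 4a + 6a′ = k.

These pairs are admissible, p ∤ A(1)B(1), and the coefficient of X in B is nonzero mod p.

For N ≥ 2, let π_N be x ↦ x^N composed on both sides with rational Möbius maps. Choose these so that π_N(∞) = ∞, and so that π_N(0) and both branch points lie in ℂ^×.

We repeatedly use an elementary observation.

**(∗)** *If α and β are coprime positive integers, then every large integer equals αN + βj with 7 ≤ N < 7+β, and j tends to infinity with that integer.*

In each application r and k remain bounded while d tends to infinity. So Proposition 5 applies in all large dimensions.

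### 6.1. SL_n(q) and SU_n(q)

Take P = 𝓛^ε, h = 1, π = π_N and k = 8(q²−1)δ. Then F is unramified at 0 and ∞. By Proposition 3(c) and (4),

n = ℓ(2k+1)N + 2kδj − 2kℓ.

The coefficients of N and j are coprime, so every large n occurs. By Proposition 5, the geometric monodromy contains SL_n(q) or SU_n(q) respectively.

By Lemma 4(a), det V = det F. Since det F₀ = 1 and ℓ is odd, this is the sign character of the cover π.

If N is odd, then n is odd, and twisting V by this character makes its determinant trivial. If N is even, the sign character is ramified at exactly two points, both rational. The quadratic extension that it defines is then a rational function field over ℚ, and we restrict V to that field.

In both cases the geometric monodromy still contains the perfect group I(V)′, and the arithmetic monodromy now lies in I(V)′. So I(V)′ is regular.

### 6.2. Symplectic groups, q odd

Take P = 𝓢, h = 1, π = π_N and k = 4δ. Then

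n/2 = (2k+1)N + kδj − 2k,

so every large even n occurs. By Propositions 2(c) and 5, the arithmetic and geometric monodromy groups both equal Sp_n(q).

If q is prime, then δ, k and the bound on N do not depend on q. Neither does the bound in Proposition 5. This proves Theorem B for odd p.

### 6.3. Spin groups, q odd

We use a theorem of Mestre ([Me]; see also [S, §9.3]). Let N be odd, and let (a₁,…,a_N) ∈ ℚ^N lie outside a certain proper Zariski closed set. Then there is a degree N map π over ℚ with zeros a₁,…,a_N and with π(∞) = ∞, which is étale over 0 and ∞ and has only odd ramification indices.

There are infinitely many rational a for which a and a−1 are both squares. By Zariski density and an affine change of variable, we may therefore assume that

a₁ = 1, a_N = 0, and a_i and a_i − 1 are squares for 1 < i < N.

Choose ε so that P = 𝓞^ε has nonsquare determinant as a quadratic space. Let P₊ and P₋ be the eigenspaces of T₀ on P. Both have dimension ℓ. Let χ_g denote the quadratic character of √g. The image of D₀ centralizes T₀. So D₀ acts on P₊ and on P₋ ⊗ χ_x through groups of order dividing ℓ.

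Take χ = χ_g and h = c∏_{i≤N′}(x − a_i), with one of the following three choices.

| Choice | N′ | g | F^{I₀} as a quadratic space |
|---|---|---|---|
| (i) | N | 1 | P₊^N |
| (ii) | N−1 | x | P₊^{N−1} |
| (iii) | N−1 | x(x−1) | P₋ ⊥ P₊^{N−2} |

Put c = 1 in (i) and (ii). In (iii), choose c ∈ ℚ^× so that gh is a square in ℚ((x−1)).

To verify the last column, note that F^{I₀} is the orthogonal sum of the inertia invariants of F₀ at the points a_i.

- At a_N in (ii) and (iii), the local monodromy is −1, so there are no invariants.
- At a₁ in (iii), the invariants are P₋. By the choice of c, Galois acts on them through a group of order dividing ℓ.
- At every other a_i, the invariants are P₊. Since g(a_i) is a square, Galois again acts through a group of order dividing ℓ.

Thus D₀ acts on F^{I₀} through a group of odd order. All T_s with s ∈ ℂ^× have odd order on F, because π has odd ramification indices. Moreover T₀² = T_∞² = 1 on F.

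Take k = 8δ. Then Proposition 3(c) and Lemma 4(b) apply, and V lifts to Spin(V). In (4) we have b = 0, so

n = ℓN′ + kd = (ℓ + 4kℓ + kδ)N′ + 2kδj + constant.

The two coefficients are coprime, and n ≡ N′ mod 2. Apply (∗) to N′. Choice (i) gives every large odd n, and each of (ii) and (iii) gives every large even n.

The space Y is split of dimension divisible by 4, so it has square determinant. Hence V has square determinant in (ii) and nonsquare determinant in (iii). So both types occur in every large even dimension.

By Proposition 5, the geometric image in Spin(V) surjects onto Ω(V). Since Spin(V) is perfect, that image is all of Spin(V). So Spin(V) is regular.

### 6.4. Orthogonal groups, q even

Here Spin^±_n(q) = Ω^±_n(q) for even n. This group is the kernel of the Dickson invariant, the homomorphism g ↦ drop(g) mod 2 on the orthogonal group.

Take P = 𝓞⁻, h = x and π = π_N. Let k ≥ 20 be even, prime to ℓ, and divisible by the odd part of δ. Both residues k ≡ 0 and k ≡ 2 mod 4 are available. The local system F is unramified at 0 and unipotent at ∞, so Proposition 3(c) applies. We have b = ℓ. Thus d is odd, and

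n/2 = ℓN + kd/2 = ℓ(2k+1)N + kδj + constant.

Each k therefore gives every large even n, with N ≡ n/2 + k/2 mod 2. So both parities of N occur for each such n.

*An invariant quadratic form.* Let ℤ_q be the ring of Witt vectors of 𝔽_q. The seed lifts to ℤ_{q^{2ℓ}}, with the symmetric form Tr(x·σy). This gives a lift F̃ of F. Geometrically, K lifts to a system K̃ over ℤ₂ given by companion matrices, and K̃[1/2] is symplectic.

Taking local invariants commutes with reduction. For the seed and its pullback, inertia has odd order or acts freely on a basis. For K̃, the transvection is nontrivial mod 2. The property is preserved by π_*.

The reduction F_x ⊗ K_{t/x} has cohomology only in degree 1, and it has no cohomology on the two boundary circles. Hence Ṽ = H¹_c(ℂ^×, F̃_x ⊗ K̃_{t/x}) is a free ℤ_q-module with reduction V. The cup product on Ṽ[1/2] is symmetric and nondegenerate.

Scale this form to be integral and nonzero mod 2. Since V is irreducible, its reduction is nondegenerate and alternating. Therefore Q(v) = ⟨v,v⟩/2 mod 2 is a geometrically invariant quadratic form on V.

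Two invariant quadratic forms with the same polarization differ by the square of an invariant linear form, so they are equal. By Proposition 2(c), the arithmetic monodromy preserves the polarization. Hence it preserves Q.

*Its type.* The cutting argument of Proposition 3 works over ℤ_q. It shows that (W,Q) is similar to F(0), which has type (−1)^N.

Modulo 2 we can write A = gg*, where g* is the reciprocal polynomial of g. Indeed Φ₃ has even exponent in A, and Φ₇ = (X³+X+1)(X³+X²+1). Then g(T₀)Y is Lagrangian in Y. On this subspace Q is additive and T₀-invariant, and T₀−1 is invertible. So Q vanishes there, and Y is split. Thus V has type (−1)^N, and both types occur.

*The Dickson invariant.* By Proposition 5, the geometric monodromy contains Ω(V). The only finite point at which V has odd drop is the rational point π(0). So the Dickson character defines a field ℚ(t, √(c(t − π(0)))) with c ∈ ℚ^×. This is a rational function field. Over it, both monodromy groups equal Ω(V).

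### 6.5. Symplectic groups, q even

Here Spin_{2n+1}(q) ≅ Sp_{2n}(q), so only the symplectic groups remain. We use a different kernel:

A = X²+X+1, B = (X−1)².

Take P = 𝓞⁻ with its alternating form, and let π be the identity. Let h be squarefree of degree e+1, with h(0) = 0. Then F(0) ≅ (Λ/B)^ℓ and F(∞) is unipotent. By (4),

d = (δ+ℓ)e + 2δj + δ.

The coefficients δ+ℓ and 2δ are coprime, so every large d occurs. Proposition 3(b) gives V(0) ≅ (Λ/A)^d, and hence n = 2d. By Proposition 2(c), the arithmetic monodromy lies in Sp_n(q). By Proposition 5, it remains to exclude an invariant quadratic form.

Apply Proposition 3(b) to V and K′. Since V⋆K′ ≅ F and A kills V(0), we get

F(0) ≅ V⋆(Λ/B).

Let (X−1)^{e₁}, …, (X−1)^{e_d} be the elementary divisors of M_!(V) ⊂ M_*(V) at the prime X−1. By (2), the number of Jordan blocks of size 2 in V⋆(Λ/B) is the number of i with e_i = 0. This number must be ℓ.

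By (1), V(0) ⊕ V(∞) therefore has exactly d − ℓ Jordan blocks with eigenvalue 1. So the drops of all local monodromies of V on ℙ¹ add up to

d + 2n − (d − ℓ) = 2n + ℓ,

which is odd. These local monodromies have product 1. If they preserved a nondegenerate quadratic form, the Dickson invariant would make the sum even. So both monodromy groups equal Sp_n(q).

Only finitely many simple groups of Lie type over 𝔽_q have bounded rank. This completes the proof of Theorem A. The case q = 2 completes the proof of Theorem B. ∎

### 6.6. The other isogeny types in type A

Write GL_n^ε for GL_n or GU_n. Every absolutely almost simple group G of type A_{n−1} over 𝔽_q is, for some ε and some divisor e of n, the quotient of

Ĝ = {(g,z) ∈ GL_n^ε × GL₁^ε : det g = z^e}

by the connected subgroup {(λ, λ^{n/e})}. By Lang's theorem, Ĝ(𝔽_q) surjects onto G(𝔽_q).

Lemma 6 with trivial Δ gives a character Z, unramified at ∞, whose arithmetic and geometric images are GL₁^ε(q). After a general translation, its ramification points have distinct images under π_N. We may assume that these images lie in ℂ^× and are not branch points of π_N.

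Repeat Section 6.1 with χ = Z^e. The formula for n changes by the constant kb, which depends only on e mod (q−ε). So all large n still occur. Let z be the ℓ-th power of the norm of Z along π_N. Then det V is z^e times the sign character.

Remove the sign character as before. The character z remains geometrically surjective, because ℓ ∤ q−ε and its inertia is unchanged. The pair (V,z) takes values in Ĝ(𝔽_q). Its geometric image contains I(V)′ × 1 and surjects onto the second factor, so it is all of Ĝ(𝔽_q). Hence G(𝔽_q) is regular for large n.

For even q, the central isogenies in types B, C, D are bijective on points. So for even q, the group G(𝔽_q) is regular for every absolutely almost simple G of large rank.
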